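\documentclass[a4paper,oneside,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ $\Box$\medskip}
\numberwithin{equation}{section}
\begin{document}

\title{Heat equations with random potentials and a sharp Gevrey threshold for null controllability by adapted controls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heat equation with a bounded random potential and one localized control that may not anticipate the potential. We prove that null controllability holds for all potentials of Gevrey order $s$ in time if and only if $s\le2$. For $s\le2$, no spatial regularity is needed, and the control cost has a deterministic bound. For every $s>2$, we construct an arbitrarily small smooth potential for which every adapted control misses zero with probability one, although each sample equation is null controllable. Approximate null controllability in probability and rapid stabilization also fail for this potential. The proofs use an observability inequality with exponentially flat sources and a moving-spike estimate.
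\end{abstract}

\section{Introduction}

We consider the controlled heat equation
\begin{equation}\label{eq:state}
\left\{
\begin{aligned}
&\partial_ty=\Delta y+a(t,x,\omega)y+I_Gu&&\text{in }(0,\infty)\times\mathcal O,\\
&y=0\quad\text{on }(0,\infty)\times\partial\mathcal O,&&y(0)=y_0,
\end{aligned}
\right.
\end{equation}
where $\mathcal O\subset\mathbb R^d$ is a bounded connected $C^2$ domain, $G\subset\mathcal O$ is open and nonempty, and $a$ is a bounded adapted random field. The question is whether an adapted control $u$ can achieve $y(T)=0$.

The deterministic theory is due to Lebeau and Robbiano \cite{LR95} and Fursikov and Imanuvilov \cite{FI96}. For each fixed $\omega$, the latter work provides a null control whose cost depends on $a$ only through $\|a\|_\infty$. That control uses the future values of $a$, so it is in general not adapted.

Equation \eqref{eq:state} is the case $b=0$ of
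\begin{equation}\label{eq:spde}
dy=(\Delta y+ay+I_Gu)\,dt+by\,dW(t).
\end{equation}
Barbu, R\u{a}\c{s}canu, and Tessitore \cite{BRT03} obtained partial controllability results for such equations. Tang and Zhang \cite{TZ09} allowed random space-dependent coefficients, using a second control that acts in the diffusion on all of $\mathcal O$. L\"u \cite{Lu11} showed that one control suffices when the random coefficient does not depend on $x$. L\"u and Zhang conjectured that one control suffices for bounded adapted $a$ and $b$; see the open problems in \cite{LZ22} and the account in \cite{HL26}.

Recent work has clarified the role of $b$. L\"u and Wang \cite{LW26a} and Liu and Wu \cite{LiuWu26} proved null controllability on the torus for coefficients that are analytic in space. Hern\'andez-Santamar\'ia and Peralta \cite{HP26} treated classes of cylindrical noises. Huang and Liu \cite{HL26} disproved the general conjecture by means of a smooth deterministic noise coefficient in dimension one. An example with deterministic coefficients becomes controllable once the noise is removed, so it does not decide the question for \eqref{eq:state}. L\"u and Wang \cite{LW26b} passed from samplewise controls to adapted ones, again with a diffusion control on the whole domain. To our knowledge, the problem for \eqref{eq:state} has remained open, even for small smooth potentials.

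Time regularity of the potential is known to matter for one particular feedback design. For deterministic one-dimensional boundary control, backstepping has been carried out under Gevrey conditions in time \cite{VTC08,MK09}, and Kannai \cite{Ka90} showed that the underlying kernel equation need not be solvable for smooth potentials. The failure of that construction does not exclude other nonanticipating controls.

We show that the answer for \eqref{eq:state} changes exactly at Gevrey order two in time. Theorem~\ref{thm:positive} gives an adapted null control whenever $a$ can be forecast a time $h$ ahead with error $O(e^{-R/h})$, for some $R>0$. This includes all potentials of Gevrey order two, with no regularity in $x$. For each $s>2$, Theorem~\ref{thm:negative} gives an arbitrarily small potential of Gevrey order $s$ such that $\mathbb P(y(T)=0)=0$. This holds in every dimension, at every time, for every initial state that is nonzero on $\mathcal O\setminus\overline G$, and for every adapted control. No moment condition is imposed on the control.

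The difficulty in the positive result is that $R$ may be small. A null control for the forecast equation costs $e^{C/h}$, and multiplying this by the forecast error gives a contraction only if $R>C$. We instead construct controls whose states are large only at the beginning of the time interval, where the forecast is most accurate. The dual estimate is proved with the parabolic frequency function of Poon \cite{Po96}, localized as in \cite{EFV06,PWZ14}.

The argument for the negative result resembles the moving-spike idea of Hu, Liu, and Tang \cite[Section~6.5]{HLT26}, which builds on \cite{LT23}. They replace the response to a short diffusion spike by a fresh Brownian increment times a profile transported by the homogeneous flow, and use this to derive a maximum principle. We place the spikes in the potential, at all times and scales. The response to one spike is, to first order, its fresh amplitude times a piece of the current state transported by the uncontrolled flow. A distant control has no time to cancel it. As in \cite{HLT26}, our exponential weight contains a random nondecreasing process; here this process absorbs the exceptional spikes. The estimates needed in our setting are proved below. The principle that randomness limits the decay of an uncontrolled linear parabolic equation appears in \cite{HPRY24}.

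Notation and standard parabolic facts are collected in Section~2. Section~3 proves the observability inequality. Section~4 constructs the random potential and bounds the state from below. The controllability theorems and an application to \eqref{eq:spde} are in Section~5. Two computations are left to the Appendix.

\section{Preliminaries}

Let $\mathbb F=\{\mathcal F_t\}_{t\ge0}$ be a complete right-continuous filtration on $(\Omega,\mathcal F,\mathbb P)$, and let $W$ be a real $\mathbb F$-Brownian motion. In particular, $\mathbb F$ may be the augmented filtration of $W$. We write $\|\cdot\|$ and $\|\cdot\|_E$ for the norms of $L^2(\mathcal O)$ and $L^2(E\cap\mathcal O)$.

A \emph{potential} is a bounded real field that is progressively measurable in $(t,\omega)$, jointly with $x$. A control is \emph{admissible} if it is progressively measurable and belongs almost surely to $L^2((0,T)\times G)$ for every $T$. For $y_0\in L^2(\mathcal O)$, equation \eqref{eq:state} is solved pathwise, and $y$ is adapted and continuous in $L^2(\mathcal O)$. For $s\ge1$, the class $\mathcal G^s$ consists of the potentials that are smooth in $t$ and satisfy
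\begin{equation}\label{eq:gevrey}
|\partial_t^na(t,x,\omega)|\le M^{n+1}(n!)^s,\qquad n\ge0,
\end{equation}
for some deterministic $M$.

In the rest of this section, $q$ is a smooth deterministic function, $\mathbb Z^d$-periodic in $x$, with $|q|\le1$. Constants depend only on $d$. Let $Q_\ell(P)$ be the space-time box with center $P$ and half-sides $\ell^2$ in time and $\ell\le1$ in space. Solutions of $\pm\partial_tv=\Delta v+qv$ in $Q_\ell(P)$ satisfy the interior estimate
\begin{equation}\label{eq:holder}
\sup_{Q_{\ell'}(P)}|v-v(P)|\le C(\ell'/\ell)^{1/2}\sup_{Q_\ell(P)}|v|,\qquad \ell'\le\ell/2.
\end{equation}
Let $X$ be an auxiliary diffusion with generator $\Delta$, started at $x$, and denote its expectation by $\mathbf E$. Solutions of $\partial_tv=\Delta v+qv$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are given by the Feynman--Kac formula
\begin{equation}\label{eq:FK}
v(t,x)=\mathbf E\Big[v(t_1,X_{t-t_1})\exp\int_0^{t-t_1}q(t-\tau,X_\tau)\,d\tau\Big].
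\end{equation}
Hence, for $0<t'-t\le1$, the fundamental solution satisfies
\begin{equation}\label{eq:kernel}
C^{-1}\le\Gamma(t',x';t,x)\,(t'-t)^{d/2}\exp\frac{\operatorname{dist}_{\mathbb T^d}(x,x')^2}{4(t'-t)}\le C.
\end{equation}

Given $y(t_1)$ and a ball $B(x',r)$ with $r<1/4$, the \emph{free evolution} from $(t_1,B(x',r))$ is the solution on $\mathbb T^d$ whose value at $t_1$ is the periodization of $I_{B(x',r)}y(t_1)$. It approximates every local solution for a short time.

\begin{lemma}\label{lem:local}
Let $y$ be continuous on $[t_1,t_2]\times\overline B(x',r)$, with $t_2-t_1\le1$ and $|y|\le S$, and let $\partial_ty=\Delta y+qy$ in the interior. Then its free evolution $v$ satisfies $|v|\le e\sup_{B(x',r)}|y(t_1)|$ and
\[
|y(t,x)-v(t,x)|\le CS\exp\Big(-\frac{r^2}{16d(t-t_1)}\Big),\qquad t_1<t\le t_2,\quad|x-x'|\le r/2.
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:FK}. The function $y$ has the same representation, with $X$ stopped on leaving the ball. The two integrands are bounded by $eS$ and agree unless $X$ leaves the ball by time $t-t_1$. In that case some coordinate moves by at least $r/(2\sqrt d)$, which has probability at most $2d\exp(-r^2/(16d(t-t_1)))$.
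\end{proof}

\section{Backward heat equations with flat sources}

Fix $M,R>0$. For $0<h\le1$ and a measurable deterministic $q$ with $|q|\le M$, consider
\begin{equation}\label{eq:adjoint}
\partial_tz+\Delta z+qz=-e^{-R/t}f\quad\text{in }(0,h)\times\mathcal O,\qquad z|_{\partial\mathcal O}=0,\qquad z(h)=z_h.
\end{equation}
No constant in this section depends on $h$, $q$, $f$, or $z_h$. Under the normalization
\begin{equation}\label{eq:normal}
\|z_h\|^2+\int_0^h\|f(t)\|^2dt=1,
\end{equation}
the energy estimate gives
\begin{equation}\label{eq:energy}
\sup_{t\le h}\|z(t)\|+\|K\|_{L^2(0,h)}\le C,\qquad K(t):=\|f(t)\|+\|z(t)\|_{H^1}.
\end{equation}
Moreover, $z\in L^2(0,h/2;H^2)\cap H^1(0,h/2;L^2)$.

\subsection{Propagation of lower bounds}

For $\tau_0>0$, put $\tau=t+\tau_0$ and $g(t,x)=\tau^{-d/2}e^{-|x|^2/(4\tau)}$. Denote the inner product and norm of $L^2(\mathcal O,g(t,x)dx)$ by $(\cdot,\cdot)_t$ and $|\cdot|_t$, and the outer unit normal by $\nu$. We use the following form of frequency monotonicity; compare \cite{Po96,EFV06,PWZ14}.

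\begin{lemma}\label{lem:frequency}
Let $w\in L^2(0,t_1;H^2\cap H^1_0)\cap H^1(0,t_1;L^2)$ vanish outside $B(0,\rho)$, and suppose that $x\cdot\nu\ge0$ on $\partial\mathcal O\cap B(0,\rho)$. Set
\[
F=\partial_tw+\Delta w,\qquad I=|w|_t^2,\qquad J=|\nabla w|_t^2,\qquad\mathcal N=\tau J/I.
\]
Then $I$ and $J$ are absolutely continuous and, almost everywhere on $\{I>0\}$,
\begin{equation}\label{eq:frequency}
I'=2J+2(w,F)_t,\qquad\mathcal N'\ge-\frac{\tau|F|_t^2}{2I}.
\end{equation}
\end{lemma}

Appendix~\ref{app:frequency} contains the computation. Under the Gaussian weight, the source in \eqref{eq:adjoint} is no larger than the error made by cutting off at a sufficiently small radius. This gives the next result.

\begin{proposition}\label{prop:balls}
For every sufficiently small $r>0$ there is $n_0$ with the following property. If \eqref{eq:normal} holds, $x_0\in\mathcal O$, $\operatorname{dist}(x_0,\partial\mathcal O)\ge r$, and $n\ge\max\{n_0,1/h\}$, then
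\[
\|z(0)\|_{B(x_0,3r)}\ge e^{-n}\quad\Longrightarrow\quad\|z(0)\|_{B(x_0,r)}\ge e^{-3n}.
\]
\end{proposition}
\begin{proof}
Translate so that $x_0=0$. Put $\kappa=e^{200}$ and $\rho=\kappa r$. Taylor's formula for the signed distance to $\partial\mathcal O$ gives $x\cdot\nu\ge r-C_{\mathcal O}\rho^2$ on $\partial\mathcal O\cap B(0,\rho)$ when $\rho$ is small. Take $r$ so small that this bound is nonnegative, $\rho^2\le32R$, and $2\kappa r^2\le1$. Constants below may depend on $r$, and $n$ is large. Set
\[
\tau_0=r^2/n,\qquad t_1=(\kappa-1)\tau_0\le h/2.
\]

Choose $\varphi\in C_c^\infty(B(0,\rho))$ equal to one on $B(0,\rho/2)$, and apply Lemma~\ref{lem:frequency} to $w=\varphi z$. Here
\[
F=-qw-\varphi e^{-R/t}f+2\nabla\varphi\cdot\nabla z+z\Delta\varphi.
\]
We have $e^{-R/t}\le e^{-\rho^2/(32\tau)}$, and $e^{-|x|^2/(8\tau)}$ has the same bound on the support of $\nabla\varphi$. Since $\rho^2/\tau\ge\kappa n$ on $[0,t_1]$,
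\begin{equation}\label{eq:source}
|F|_t\le MI^{1/2}+C\tau^{-d/4}e^{-\rho^2/(32\tau)}K(t)\le MI^{1/2}+Ce^{-5n}K(t).
\end{equation}

By hypothesis, $I(0)\ge e^{-9n/4}e^{-2n}\ge e^{-5n}$. The first identity in \eqref{eq:frequency} gives $(I^{1/2})'\ge-|F|_t$. By \eqref{eq:energy}, \eqref{eq:source}, and Gronwall's inequality, $I^{1/2}\ge ce^{-5n/2}$ on $[0,t_1]$. Therefore $|F|_t\le(M+K)I^{1/2}$, and \eqref{eq:frequency} yields
\[
\mathcal N(t)\ge\mathcal N(0)-C,\qquad(\log I)'\ge\frac{2(\mathcal N(0)-C)}{\tau}-2(M+K).
\]
Integrate the second inequality over $[0,t_1]$. Since $I(t_1)\le C\tau_0^{-d/2}$, we obtain $400(\mathcal N(0)-C)\le6n$. Thus $\mathcal N(0)\le n/64$ for large $n$.

Finally, $xg=-2\tau\nabla g$ and integration by parts give
\[
\int|x|^2w^2g=2\tau\int(dw^2+2w\,x\cdot\nabla w)g\le2d\tau I+\frac12\int|x|^2w^2g+8\tau^2J.
\]
At $t=0$, it follows that
\[
\int_{|x|\ge r}w^2g\le\frac{4d+16\mathcal N(0)}{n}\,I(0)\le\frac12I(0).
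\]
Hence $\|z(0)\|_{B(0,r)}^2\ge\frac12\tau_0^{d/2}e^{-5n}\ge e^{-6n}$.
\end{proof}

\subsection{An observability inequality and its dual}

A chain of balls now gives an inequality in which the source has a small coefficient, whatever the value of $R$.

\begin{proposition}\label{prop:obs}
There are $h_*\in(0,1]$ and $C_*>0$, depending only on $\mathcal O,G,M,R$, such that, for $h\le h_*$, all solutions of \eqref{eq:adjoint} satisfy
\begin{equation}\label{eq:obs}
\|z(0)\|^2\le e^{2C_*/h}\int_0^h\|z\|_G^2\,dt+e^{-4/h}\Big(\|z_h\|^2+\int_0^h\|f\|^2dt\Big).
\end{equation}
\end{proposition}
\begin{proof}
We may assume \eqref{eq:normal} and $\|z(0)\|>e^{-2/h}$. For small $r$, the set $\mathcal O_r=\{x\in\mathcal O:\operatorname{dist}(x,\partial\mathcal O)\ge r\}$ is connected, and every point of $\mathcal O$ is within distance $r$ of it. Fix such an $r$, small enough for Proposition~\ref{prop:balls} and such that $B(x_G,2r)\subset G$ for some $x_G$. Take a finite $r$-net $\{x_i\}$ of $\mathcal O_r$ containing $x_G$.

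The balls $B(x_i,3r)$ cover $\mathcal O$. For small $h$, one of them therefore satisfies $\|z(0)\|_{B(x_i,3r)}\ge e^{-3/h}$. Join $x_i$ to $x_G$ by distinct net points with steps at most $2r$. The ball of radius $r$ about each point lies in the ball of radius $3r$ about the next. Repeated use of Proposition~\ref{prop:balls} gives
\begin{equation}\label{eq:chain}
\|z(0)\|_{B(x_G,r)}\ge e^{-C_1/h}.
\end{equation}

Choose $\varphi\in C_c^\infty(G)$ equal to one on $B(x_G,r)$. Testing \eqref{eq:adjoint} with $\varphi^2z$ gives
\[
\frac d{dt}\|\varphi z\|^2\ge-C\|z\|_G^2-e^{-2R/t}\|f\|^2.
\]
Integrate over $(0,t)$ and average over $t\in(0,\delta)$, where $\delta=h\min\{1,R/(2C_1)\}$. Together with \eqref{eq:chain}, this gives
\[
e^{-2C_1/h}\le\frac C\delta\int_0^h\|z\|_G^2\,dt+e^{-4C_1/h}.
\]
For small $h$, the integral is thus at least $che^{-2C_1/h}$. Since $\|z(0)\|\le C$, we obtain \eqref{eq:obs}.
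\end{proof}

The dual statement bounds both the final state and a weighted norm of the trajectory.

\begin{corollary}\label{cor:control}
For $h\le h_*$ and $y_0\in L^2(\mathcal O)$, there is $u\in L^2((0,h)\times G)$ such that the solution $\widehat y$ of \eqref{eq:state}, with $q$ in place of $a$, satisfies
\begin{equation}\label{eq:control}
\|u\|_{L^2}\le e^{C_*/h}\|y_0\|,\qquad
\|\widehat y(h)\|^2+\int_0^he^{-2R/t}\|\widehat y(t)\|^2dt\le e^{-4/h}\|y_0\|^2.
\end{equation}
If $q$ and $y_0$ depend measurably on a parameter, jointly with their other variables, then so does $u$.
\end{corollary}
\begin{proof}
Write $(\widehat y(h),e^{-R/t}\widehat y)=\mathcal Sy_0+\mathcal Ku$ in $L^2(\mathcal O)\times L^2((0,h)\times\mathcal O)$. Integration by parts shows that $\mathcal S^*(z_h,f)=z(0)$ and $\mathcal K^*(z_h,f)=z|_G$. Thus \eqref{eq:obs} reads
\[
\mathcal S\mathcal S^*\le\mathcal Q:=e^{2C_*/h}\mathcal K\mathcal K^*+e^{-4/h}\operatorname{Id}.
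\]
Set $\zeta=\mathcal Q^{-1}\mathcal Sy_0$ and $u=-e^{2C_*/h}\mathcal K^*\zeta$. Then $\mathcal Sy_0+\mathcal Ku=e^{-4/h}\zeta$, and
\[
e^{-2C_*/h}\|u\|_{L^2}^2+e^{4/h}\|\mathcal Sy_0+\mathcal Ku\|^2
=\langle\mathcal Q\zeta,\zeta\rangle=\langle y_0,\mathcal S^*\zeta\rangle\le\|y_0\|\langle\mathcal Q\zeta,\zeta\rangle^{1/2}.
\]
This proves \eqref{eq:control}. The Duhamel series in $q$ show that $\mathcal S$, $\mathcal K$, and $\mathcal K^*$ are strongly measurable in the parameter. Since $\mathcal Q$ is bounded above and below uniformly in the parameter, a Neumann series gives the same property for $\mathcal Q^{-1}$.
\end{proof}

\section{Heat equations with random spike potentials}

Fix $s>2$ and $\varepsilon\in(0,1]$. Choose $\theta\in(0,1/10)$ and an integer $m$ such that
\[
\beta:=\frac{1+\theta}{1-3\theta}<\frac s2,\qquad m\ge\frac4\theta.
\]
To each integer $k\ge1$ we attach the quantities
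\begin{equation}\label{eq:scales}
h=2^{-k},\qquad L=h^{3\theta-1},\qquad r=h^{\theta/2},\qquad N=\lceil h^{-1-\theta}\rceil.
\end{equation}
Their dependence on $k$ is suppressed, also inside sums over $k$.

\subsection{Construction of the potential}

Let $\mathcal T_k$ be the indexed family of functions
\[
\cos2\pi(n_0t+n\cdot x),\qquad\sin2\pi(n_0t+n\cdot x),
\]
where $(n_0,n)\in\mathbb Z^{1+d}$, $|n_0|\le N^2$, and $|n|_\infty\le N$. It has at most $CN^{d+2}$ members. Put $\chi(\tau)=\exp(-(1-\tau^2)^{-m})$ for $|\tau|<1$ and $\chi(\tau)=0$ otherwise. For $j\ge0$, the function $\chi_{k,j}(t)=\chi(t/h-j-2)$ is supported in $[(j+1)h,(j+3)h]$.

The Haar coefficients
\[
\xi_{k,j}=h^{-1/2}\big[2W((j+\tfrac12)h)-W(jh)-W((j+1)h)\big]
\]
are independent standard normal variables. Applying a fixed Borel map to $\xi_{k,j}$, we obtain independent variables $\eta_{k,j,\phi}$, $\phi\in\mathcal T_k$, each uniform on $[-1,1]$ and $\mathcal F_{(j+1)h}$-measurable. We call them amplitudes. The increments of $W$ after $jh$ are independent of $\mathcal F_{jh}$, and the Haar function of $\xi_{k,j}$ is orthogonal to the restrictions to $[jh,\infty)$ of all the others. Consequently,
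\begin{equation}\label{eq:fresh}
\eta_{k,j,\phi}\ \text{ is independent of }\ \mathcal F_{jh}\vee\sigma(\text{all other amplitudes}).
\end{equation}
Define
\begin{equation}\label{eq:potential}
a(t,x)=\sum_{k\ge k_0}e^{-L}\sum_{j\ge0}\chi_{k,j}(t)\sum_{\phi\in\mathcal T_k}\eta_{k,j,\phi}\,\phi(t,x).
\end{equation}
This field is periodic in $x$ and adapted to the filtration of $W$. The factors $e^{-L}$ give it the required regularity.

\begin{lemma}\label{lem:gevrey}
If $k_0$ is large, then, for all values of the amplitudes in $[-1,1]$,
\begin{equation}\label{eq:small}
|\partial_t^n\partial_x^\alpha a|\le\varepsilon(n!)^s(|\alpha|!)^{s/2},\qquad n\ge0,\quad\alpha\in\mathbb N_0^d.
\end{equation}
\end{lemma}

See Appendix~\ref{app:gevrey} for the proof. We fix such a $k_0$, large enough that $r<1/4$ and $4h\le1$ for $k\ge k_0$. In particular, $|a|\le1$.

\subsection{A moving-spike estimate}

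Fix $y_0\in L^2(\mathcal O)$ and an admissible control, and let $y$ solve \eqref{eq:state} with the potential \eqref{eq:potential}. Put $D=\mathcal O\setminus\overline G$. In $(0,\infty)\times D$, the state is smooth and solves $\partial_ty=\Delta y+ay$. If $y_0$ is continuous in $D$, then $y$ is continuous in $[0,\infty)\times D$. Unless otherwise stated, constants in the rest of this section are deterministic and independent of $u$ and $y_0$.

A \emph{site} of scale $k$ is a point $x'\in h\mathbb Z^d$ with $\overline B(x',r)\subset D$. Given a site and $j\ge0$, let $v$ be the free evolution from $(jh,B(x',r))$, and set
\[
t'=(j+4)h,\qquad F=v(t',x').
\]
The control enters $F$ only through $y(jh)$. For $\phi\in\mathcal T_k$, let $F_\phi(\eta)$ denote $F$ as a function of the single amplitude $\eta=\eta_{k,j,\phi}$, with $y(jh)$ and all other amplitudes held fixed. By \eqref{eq:FK},
\begin{equation}\label{eq:entire}
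F_\phi(\eta)=\mathbf E[Ze^{\eta U}],\qquad|U|\le1,\qquad|Z|\le e|v(jh,X_{4h})|,
\end{equation}
where $Z$ and $U$ do not involve $\eta$. Let $p_\phi$ be the Taylor polynomial of $F_\phi$ at zero of order $1/h$. We call $(k,j)$ \emph{bad} if
\[
|p_\phi'(\eta_{k,j,\phi})|>e^L|p_\phi(\eta_{k,j,\phi})|
\]
for some site and some $\phi\in\mathcal T_k$, and \emph{good} otherwise. This event belongs to $\mathcal F_{t'}$. The bad pairs are recorded by
\[
\varpi(t)=\sum_{(k,j)\text{ bad}}h^{-2}e^{-|t-jh|},\qquad\Xi(t)=\int_0^t\varpi(\tau)\,d\tau.
\]
The next lemma is the only place where adaptedness of the control is used.

\begin{lemma}\label{lem:clock}
Almost surely, $\varpi$ is finite everywhere. Moreover,
\[
\mathbb E\,\Xi(t)\le Ct,\qquad\limsup_{n\to\infty}\frac{\Xi(n)}n\le C\quad\mathbb P\text{-a.s.}
\]
\end{lemma}
\begin{proof}
If a polynomial $p$ of degree at most $n$ satisfies $|p'(\eta)|>e^L|p(\eta)|$, then $\eta$ is within $ne^{-L}$ of a complex root of $p$. This follows from the partial fraction expansion of $p'/p$. The real numbers with this property have measure at most $2n^2e^{-L}$.

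Since $y(jh)$ is $\mathcal F_{jh}$-measurable, the coefficients of $p_\phi$ are measurable with respect to the $\sigma$-algebra in \eqref{eq:fresh}. Conditioning on it, and then summing over sites and $\phi$, gives
\begin{equation}\label{eq:bad}
\mathbb P\big((k,j)\text{ is bad}\mid\mathcal F_{jh}\big)\le Ch^{-d}N^{d+2}h^{-2}e^{-L}\le Ce^{-L/2}.
\end{equation}
Hence $\mathbb E\varpi(t)\le C\sum_kh^{-3}e^{-L/2}\le C$. Since $\varpi(t)\le e^t\varpi(0)$, the first two assertions follow.

Let $Y_i$ be the sum of $h^{-2}$ over the bad pairs with $jh\in[i,i+1)$. It is $\mathcal F_{i+2}$-measurable. By \eqref{eq:bad} and Minkowski's inequality, $\mathbb E[Y_i^2\mid\mathcal F_i]\le C$. The strong law for martingale differences, applied separately to even and odd $i$, gives $\limsup n^{-1}\sum_{i<n}Y_i\le C$. Finally,
\[
\Xi(n)\le2\sum_{i<n}Y_i+\sum_{i\ge n}e^{n-i}Y_i.
\]
The last sum is bounded in $L^2(\Omega)$ uniformly in $n$, so it is $o(n)$ almost surely by the Borel--Cantelli lemma.
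\end{proof}

For a good pair, the state during the spikes is bounded by its later value at any nearby site.

\begin{proposition}\label{prop:spike}
The following holds for all sufficiently large $k$. Let $(k,j)$ be good and let $x'$ be a site. Suppose that $y$ is continuous and $|y|\le S$ on $[jh,t']\times\overline B(x',r)$. Then
\begin{equation}\label{eq:spike}
|y(t,x)|\le\exp\Big(3L+\frac{|x-x'|^2}{4h}\Big)\Big(|y(t',x')|+Se^{-r^2/(64dh)}\Big)
\end{equation}
whenever $|t-(j+2)h|\le h/2$ and $|x-x'|\le r/2$.
\end{proposition}
\begin{proof}
Write $\Gamma(t,x)=\Gamma(t',x';t,x)$ and $w=\chi_{k,j}\Gamma v$. This function is continuous and supported in a time interval of length $2h$, so we may regard it as a function on $\mathbb T^{1+d}$.

\medskip\noindent\emph{Step 1: Fourier coefficients of $w$.}
Duhamel's formula gives
\[
F_\phi'(\eta_{k,j,\phi})=e^{-L}\iint w\phi\,dx\,dt.
\]
By \eqref{eq:entire}, both $|F_\phi-p_\phi|$ and $|F_\phi'-p_\phi'|$ are at most $CS/(1/h)!\le CSe^{-1/h}$ on $[-1,1]$. Since $(k,j)$ is good,
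\begin{equation}\label{eq:fourier}
\Big|\iint w\phi\,dx\,dt\Big|\le e^{2L}\big(|F|+CSe^{-1/h}\big),\qquad\phi\in\mathcal T_k.
\end{equation}

\noindent\emph{Step 2: The maximum of $w$.}
We claim that
\begin{equation}\label{eq:maxw}
\max|w|\le CN^{d+2}e^{2L}\big(|F|+Se^{-1/h}\big).
\end{equation}
Assume $w\ne0$, and let $|w|$ attain its maximum at $P$. If $\chi_{k,j}(P)\le e^{-1/h}$, then $|w(P)|\le Ch^{-d/2}Se^{-1/h}$, which suffices.

Otherwise, the argument $\tau$ of $\chi$ at $P$ satisfies $1-\tau^2\ge h^{1/m}$. Put $\ell=h^{1+\theta/4}$ and $\ell'=h^{1+\theta/2}$. On $Q_\ell(P)$, the oscillation of $\log\chi_{k,j}$ is at most
\[
Ch^{-2-1/m}\ell^2\le Ch^{\theta/4}.
\]
By \eqref{eq:kernel}, the oscillation of $\log\Gamma$ there is at most $C(1+\ell/h+\ell^2/h^2)\le C$. The maximality of $P$ therefore gives $|v|\le C|v(P)|$ on $Q_\ell(P)$. Apply \eqref{eq:holder} to $v$, and also to $\Gamma$, which solves the adjoint equation. We obtain
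\[
\sup_{Q_{\ell'}(P)}|w-w(P)|\le Ch^{\theta/8}|w(P)|.
\]

Let $\Phi$ be the product of the Fej\'er kernels of degree $N^2$ in time and degree $N$ in each space variable, centered at $P$. It is nonnegative with integral one. Its mass outside $Q_{\ell'}(P)$ is at most $C/(N\ell')\le Ch^{\theta/2}$. For large $k$, it follows that $|\iint w\Phi|\ge|w(P)|/2$. Moreover, $\Phi$ is a linear combination of the members of $\mathcal T_k$ with coefficients in $[-1,1]$. Thus \eqref{eq:fourier} implies \eqref{eq:maxw}.

\medskip\noindent\emph{Step 3: Return to the controlled state.}
At the point $(t,x)$ of the statement, $\chi_{k,j}(t)\ge\chi(1/2)$ and $h\le t'-t\le3h$. Hence \eqref{eq:kernel} gives
\[
|v(t,x)|\le Ce^{|x-x'|^2/(4h)}\max|w|.
\]
By Lemma~\ref{lem:local}, replacing $v$ by $y$ at $(t,x)$ and at $(t',x')$ causes errors of at most $CSe^{-r^2/(64dh)}$. Since $CN^{d+2}\le e^L$ for large $k$, estimate \eqref{eq:spike} follows from \eqref{eq:maxw}.
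\end{proof}

\subsection{A weighted lower bound}

The number $S$ in \eqref{eq:spike} depends on the control and has no a priori bound. We remove it by working at the maximum point of a weighted state, with a scale chosen according to that point. The argument is pathwise on the event $\{\varpi(0)<\infty\}$.

\begin{proposition}\label{prop:lower}
For $0<\rho<1/4$, there are constants $\lambda_*,c>0$ with the following property. Let $\overline B(x_*,2\rho)\subset D$ and $B=B(x_*,\rho)$. Suppose that $t_0\ge0$, that $y$ is continuous on $[t_0,\infty)\times\overline B$, and that $y(t_0,x_*)\ne0$. Then, for all $T'\ge t_0+1$,
\begin{equation}\label{eq:lower}
\max_{T'-1\le t\le T'}\|y(t)\|\ge c\,|y(t_0,x_*)|\exp\big(-\lambda_0-\lambda_*T'-\Xi(T')\big).
\end{equation}
Here $\lambda_0<\infty$ is independent of $T'$ and depends on the state and on $\omega$ only through $y(t_0)|_B$.
\end{proposition}
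\begin{proof}
Define
\[
\delta(x)=1-|x-x_*|^2/\rho^2,\qquad\psi(x)=\delta(x)^{-m},
\]
\[
\lambda(t)=\lambda_*+\lambda_0e^{-(t-t_0)}+\varpi(t),\qquad\Lambda(t)=\int_{t_0}^t\lambda(\tau)\,d\tau.
\]
The function $\log\lambda$ is $1$-Lipschitz. The weighted state $e^{\Lambda-\psi}|y|$ extends continuously to $[t_0,T']\times\overline B$, with value zero on $\partial B$. Let its maximum $\mathfrak m>0$ be attained at $(t,x)$. Put
\[
\mu=\big(\lambda(t)+|\nabla\psi(x)|^2\big)^{1/2},
\]
and choose $k$ so that $\mu\le h^{\theta-1}\le2\mu$. Taking $\lambda_*$ large makes $h$ as small as we wish, uniformly in $\lambda_0$ and $\omega$. We will show that $t>T'-3h$.

\medskip\noindent\emph{Step 1: Variation of the weight.}
We have $\delta(x)^{-m-1}\le C(1+|\nabla\psi(x)|)\le C\mu$, so $\delta(x)\ge ch^{\theta/4}$. Since $r=h^{\theta/2}$, the ball $\overline B(x,2r)$ lies in $B$, and $\delta$ is comparable to $\delta(x)$ on it. On this ball,
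\begin{equation}\label{eq:psi}
|\nabla\psi|\le C\mu,\qquad|\nabla^2\psi|\le C\mu h^{-\theta/4}.
\end{equation}
Also, $h\mu^2\le h^{2\theta-1}$ and $r\mu\le h^{3\theta/2-1}$. Thus, at points of $[t_0,T']\times\overline B(x,2r)$ whose time is within $3h$ of $t$, maximality gives
\begin{equation}\label{eq:S}
|y|\le S:=|y(t,x)|\exp\big(Ch^{3\theta/2-1}\big).
\end{equation}
Since $r^2/h=h^{\theta-1}$,
\begin{equation}\label{eq:error}
Se^{-r^2/(64dh)}\le|y(t,x)|\exp(-ch^{\theta-1}).
\end{equation}

\noindent\emph{Step 2: Exclusion of $t_0+3h\le t\le T'-3h$.}
Choose $j$ with $|t-(j+2)h|\le h/2$, and put $t'=(j+4)h$. Then $[jh,t']\subset[t_0,T']$. The pair $(k,j)$ is good, since otherwise
\[
\mu^2\ge\varpi(t)\ge h^{-2}e^{-3h}>h^{2\theta-2}.
\]
Choose $x'\in h\mathbb Z^d$ with $x'=x-h\nabla\psi(x)+O(h)$. Then $|x-x'|\le Ch^\theta\le r/2$, so $x'$ is a site. Taylor's formula, \eqref{eq:psi}, and $t'-t\ge3h/2$ give
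\begin{align*}
\psi(x')-\psi(x)&=-h|\nabla\psi(x)|^2+o(h\mu^2),\\
|x-x'|^2/(4h)&=\tfrac14h|\nabla\psi(x)|^2+o(h\mu^2),\\
\Lambda(t)-\Lambda(t')&\le-h\lambda(t),
\end{align*}
with uniform remainders as $h\to0$. Moreover, $h\mu^2\ge h^{2\theta-1}/4$, so $L=o(h\mu^2)$. By maximality,
\[
|y(t',x')|\le|y(t,x)|\exp\big(\Lambda(t)-\Lambda(t')+\psi(x')-\psi(x)\big).
\]
Insert these bounds and \eqref{eq:error} into \eqref{eq:spike}, and divide by $|y(t,x)|$. The result is
\[
1\le\exp(-h\mu^2/2)+\exp\big(Ch^{2\theta-1}-ch^{\theta-1}\big),
\]
which is false for small $h$.

\medskip\noindent\emph{Step 3: Exclusion of $t<t_0+3h$.}
Put $Y=\max_{\overline B}|y(t_0)|$. Lemma~\ref{lem:local} on $[t_0,t]\times\overline B(x,r)$, together with \eqref{eq:error}, gives $|y(t,x)|\le eY+|y(t,x)|/2$ for small $h$. Hence
\begin{equation}\label{eq:initial}
\mathfrak m\le CYe^{\Lambda(t)}.
\end{equation}
We now fix $\lambda_*$ so that all preceding estimates hold and $3h\le1/2$.

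Set $\mu_0=\lambda(t_0)^{1/2}$ and $\tau=\mu_0^{-1-\theta/2}$. Since $\mu\ge\mu_0/2$, we have $h\le4\mu_0^{-1-\theta}$. For large $\lambda_0$, it follows that $3h\le\tau/2$, and therefore
\[
\Lambda(t_0+\tau)-\Lambda(t)\ge c\mu_0^{1-\theta/2},\qquad\Lambda(t_0+\tau)\le C\mu_0^{1-\theta/2}=o(1/\tau).
\]
Let $v$ be the free evolution from $(t_0,B(x_*,\rho/2))$. By \eqref{eq:FK}, $|v(t_0+\tau,x_*)|\ge|y(t_0,x_*)|/2$ once $\tau$ is small in terms of $y(t_0)|_B$. On $[t_0,t_0+\tau]\times\overline B(x_*,\rho/2)$, we have $|y|\le C\mathfrak m$. Lemma~\ref{lem:local} and \eqref{eq:initial} now give
\[
\tfrac12|y(t_0,x_*)|\le C\mathfrak m\big(e^{-\Lambda(t_0+\tau)}+e^{-c/\tau}\big)\le CY\exp\big(-c\mu_0^{1-\theta/2}\big).
\]
Since $\mu_0^2\ge\lambda_0$, this is false when $\lambda_0$ is large in terms of $y(t_0)|_B$.

\medskip\noindent\emph{Step 4: Conclusion.}
We have proved that $t\ge T'-1/2$. Since $\psi\ge\psi(x_*)$, comparison with the point $(t_0,x_*)$ gives
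\[
|y(t_0,x_*)|\le e^{\Lambda(T')}\sup_{[T'-1/2,T']\times B}|y|.
\]
The interior $L^2$--$L^\infty$ estimate in $(T'-1,T']\times B(x_*,2\rho)$ bounds this supremum by $C\max_{[T'-1,T']}\|y\|$. Finally, $\Lambda(T')\le\lambda_0+\lambda_*T'+\Xi(T')$.
\end{proof}

\section{Adapted controls and the Gevrey threshold}

\subsection{Formulation and controllability theorems}

Equation \eqref{eq:state} is \emph{null controllable at time $T$} if, for every $y_0\in L^2(\mathcal O)$, some admissible control gives $y(T)=0$ almost surely. Our sufficient condition concerns the accuracy with which the potential can be forecast.

\begin{assumption}\label{ass:forecast}
There are constants $M,R>0$ such that $|a|\le M$ and, for every $t_0>0$, there is an $\mathcal F_{t_0}\otimes\mathcal B((t_0,t_0+1]\times\mathcal O)$-measurable field $a^{t_0}$ with
\[
|a(t,x)-a^{t_0}(t,x)|\le Me^{-R/(t-t_0)},\qquad t_0<t\le t_0+1,\quad x\in\mathcal O.
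\]
\end{assumption}

Under this condition, the control cost has the same order in small time as for the deterministic heat equation.

\begin{theorem}\label{thm:positive}
Every $a\in\mathcal G^2$ satisfies Assumption~\ref{ass:forecast}. Under that assumption, for all $T>0$ and $y_0\in L^2(\mathcal O)$, there is an admissible control such that
\[
y(T)=0,\qquad\|u\|_{L^2((0,T)\times G)}\le e^{C(1+1/T)}\|y_0\|,\qquad\mathbb P\text{-a.s.}
\]
The constant $C$ depends only on $\mathcal O,G,M,R$.
\end{theorem}

Above order two, even controls with no finite moments are insufficient.

\begin{theorem}\label{thm:negative}
Let $s>2$ and $\varepsilon\in(0,1]$. There is a potential satisfying \eqref{eq:small}, adapted to the filtration of $W$ and not depending on $\mathcal O$ or $G$, with the following properties. Let $B_0$ be a ball with $\overline{B_0}\subset\mathcal O\setminus\overline G$, and let $y_0\in L^2(\mathcal O)$ satisfy $\|y_0\|_{B_0}>0$.
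\begin{description}
\item[(i)] For every $T>0$ and every admissible control, $\mathbb P(y(T)=0)=0$.
\item[(ii)] If $y_0$ is continuous in $\mathcal O\setminus\overline G$, then for every $T>0$ there is $C$ such that
\[
\sup_{u\text{ admissible}}\mathbb P(\|y(T)\|\le\delta)\le\frac C{\log(1/\delta)},\qquad0<\delta<\tfrac12.
\]
\item[(iii)] There is a deterministic $\gamma<\infty$, independent of $y_0$, such that every admissible control satisfies
\[
\limsup_{t\to\infty}\frac1t\log\|y(t)\|\ge-\gamma,\qquad\mathbb P\text{-a.s.}
\]
\end{description}
\end{theorem}

The classes $\mathcal G^s$ increase with $s$, so the two theorems determine the threshold.

\begin{corollary}\label{cor:threshold}
Suppose that $\mathcal O\setminus\overline G\ne\varnothing$, and let $T>0$ and $s\ge1$. Equation \eqref{eq:state} is null controllable at time $T$ for every $a\in\mathcal G^s$ if and only if $s\le2$.
\end{corollary}

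\begin{remark}
Multiplying the state and the control by $e^{(\gamma+1)t}$ replaces $a$ by $a+\gamma+1$. For this bounded smooth potential, (iii) shows that $\|y(t)\|$ is almost surely unbounded under every admissible control. Thus stabilizability itself can fail.

Corollary~\ref{cor:threshold} concerns classes of potentials and does not classify individual ones. For example, every bounded deterministic potential satisfies Assumption~\ref{ass:forecast}, however rough it is.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:positive}}

Let $a$ satisfy \eqref{eq:gevrey} with $s=2$. Its time derivatives at $t_0>0$ can be computed from the left, so they are $\mathcal F_{t_0}\otimes\mathcal B(\mathcal O)$-measurable. For $t>t_0$, put
\[
n=\Big\lfloor\frac1{eM(t-t_0)}\Big\rfloor,\qquad a^{t_0}(t,x)=\sum_{0\le i<n}\partial_t^ia(t_0,x)\frac{(t-t_0)^i}{i!}.
\]
Taylor's formula gives
\[
|a-a^{t_0}|\le M^{n+1}n!\,(t-t_0)^n\le Me^{-n}\le eM\exp\Big(-\frac1{eM(t-t_0)}\Big).
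\]
This proves the first assertion.

Now suppose that Assumption~\ref{ass:forecast} holds. Take $h_*$ and $C_*$ from Proposition~\ref{prop:obs}, for the bound $2M$. On an interval $(t_0,t_0+h)$ with $h\le h_*$, use the control of Corollary~\ref{cor:control} for the potential $a^{t_0}$ and initial state $y(t_0)$. This control is $\mathcal F_{t_0}$-measurable. The difference between the true and forecast states starts from zero and solves
\[
\partial_t(y-\widehat y)=(\Delta+a)(y-\widehat y)+(a-a^{t_0})\widehat y.
\]
By \eqref{eq:control},
\[
\|y(t_0+h)\|\le\|\widehat y(t_0+h)\|+Me^M\int_0^he^{-R/t}\|\widehat y(t_0+t)\|\,dt\le Ce^{-2/h}\|y(t_0)\|.
\]
After decreasing $h_*$, we therefore have, pathwise,
\begin{equation}\label{eq:step}
\|y(t_0+h)\|\le e^{-1/h}\|y(t_0)\|,\qquad\|u\|_{L^2((t_0,t_0+h)\times G)}\le e^{C_*/h}\|y(t_0)\|.
\end{equation}

We iterate on shrinking intervals, in the manner of \cite{LR95}. Set
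\[
\varrho=\frac{C_*+1}{C_*+2},\qquad t_0=\frac12\min\{T,h_*\},\qquad h_i=(1-\varrho)\varrho^it_0,\qquad t_{i+1}=t_i+h_i.
\]
Then $t_i\uparrow2t_0\le T$ and
\[
\sum_{l<i}\frac1{h_l}=(C_*+1)\Big(\frac1{h_i}-\frac1{h_0}\Big).
\]
Apply \eqref{eq:step} on each $(t_i,t_{i+1})$, and take $u=0$ outside $(t_0,2t_0)$. We obtain $y(t_i)\to0$ and
\[
\|u\|_{L^2((t_i,t_{i+1})\times G)}\le\exp\Big(M+\frac{C_*+1}{h_0}-\frac1{h_i}\Big)\|y_0\|.
\]
Summation gives the asserted cost bound, so $u$ is admissible. Continuity of the state gives $y(2t_0)=0$, and hence $y(T)=0$.\ $\Box$

\subsection{Proof of Theorem~\ref{thm:negative}}

Take the potential \eqref{eq:potential}. Fix $\rho\in(0,1/4)$ such that $\overline B(x,2\rho)\subset D$ for all $x\in B_0$. Since $y(t)\to y_0$ in $L^2$ as $t\downarrow0$, almost every path has arbitrarily small times $t_0>0$ and points $x_*\in B_0$ with $y(t_0,x_*)\ne0$. Proposition~\ref{prop:lower} is pathwise, so these choices may depend on $\omega$.

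For (i), replace $u$ by zero after $T$. This does not change $y(T)$, and it gives $\|y(t)\|\le e\|y(T)\|$ on $[T,T+1]$. Choose $t_0<T$ and apply \eqref{eq:lower} with $T'=T+1$. The right-hand side is positive almost surely by Lemma~\ref{lem:clock}.

For (ii), use the same argument with $t_0=0$ and a deterministic point $x_*\in B_0$ where $y_0(x_*)\ne0$. Then $\lambda_0$ is deterministic and independent of $u$. Thus
\[
\|y(T)\|\ge c\,e^{-\Xi(T+1)},\qquad\mathbb E\,\Xi(T+1)\le C(T+1),
\]
with constants independent of $u$. Markov's inequality proves (ii).

For (iii), let $T'\to\infty$ through the integers in \eqref{eq:lower}. The last assertion of Lemma~\ref{lem:clock} gives the result with $\gamma=\lambda_*+C$.\ $\Box$

\subsection{A stochastic heat equation with one control}

Consider \eqref{eq:spde} with Dirichlet conditions and a bounded progressively measurable coefficient $b=b(t,\omega)$. Put
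\[
\mathcal E(t)=\exp\Big(\int_0^tb\,dW-\frac12\int_0^tb^2d\tau\Big).
\]
By It\^o's formula, $(y,u)$ solves \eqref{eq:spde} if and only if $(y/\mathcal E,u/\mathcal E)$ solves \eqref{eq:state}. The transformation preserves admissibility and the event $\{y(T)=0\}$. Hence Corollary~\ref{cor:threshold} and Theorem~\ref{thm:negative}(i) hold for \eqref{eq:spde}, for every such $b$. In the positive case, the $L^2$ norm of the control has moments of all orders, because $\sup_{t\le T}\mathcal E(t)$ does.

For a concrete example, let $V\in L^\infty(\mathcal O)$ and
\[
a(t,x)=V(x)\int_0^t\exp\Big(-(t-\tau)-\frac1{t-\tau}\Big)\sin W(\tau)\,d\tau.
\]
Restricting the integral to $(0,t_0)$ gives a forecast with error at most $\|V\|_\infty e^{-1/(t-t_0)}$. With this potential, \eqref{eq:spde} is therefore null controllable at every time by one drift control, although $V$ need not be continuous.

\section{Appendix}

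\subsection{Proof of Lemma~\ref{lem:frequency}}\label{app:frequency}

We first assume that $w$ is smooth in time with values in $H^2\cap H_0^1$. Define
\[
\mathcal Dw=\partial_tw+\frac{x\cdot\nabla w}{2\tau},\qquad\mathcal Lw=\Delta w-\frac{x\cdot\nabla w}{2\tau}.
\]
Then $\mathcal Dw+\mathcal Lw=F$ and $(\mathcal Lw,w)_t=-J$. Since $\partial_tg+\operatorname{div}(xg/(2\tau))=0$,
\[
\frac d{dt}\int_{\mathcal O}\zeta g=\int_{\mathcal O}(\mathcal D\zeta)g-\frac1{2\tau}\int_{\partial\mathcal O}\zeta\,(x\cdot\nu)g.
\]
Taking $\zeta=w^2$ gives $I'=2J+2(w,F)_t$. For $\zeta=|\nabla w|^2$, use
\[
\mathcal D|\nabla w|^2=2\nabla w\cdot\nabla\mathcal Dw-\frac{|\nabla w|^2}\tau,\qquad
\mathcal Dw=\frac{(x\cdot\nu)\partial_\nu w}{2\tau}\quad\text{on }\partial\mathcal O.
\]
Integration by parts gives
\[
J'+\frac J\tau=2|\mathcal Lw|_t^2-2(\mathcal Lw,F)_t+\frac1{2\tau}\int_{\partial\mathcal O}(x\cdot\nu)|\partial_\nu w|^2g.
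\]
Mollification in time extends the integrated forms of both identities to the stated class of $w$.

The boundary term is nonnegative. Put $\zeta=\mathcal Lw+(J/I)w$, so that $|\zeta|_t^2=|\mathcal Lw|_t^2-J^2/I$. The two identities give
\[
\mathcal N'\ge\frac{2\tau}I\big(|\zeta|_t^2-(\zeta,F)_t\big)\ge-\frac{\tau|F|_t^2}{2I}.\qquad\Box
\]

\subsection{Proof of Lemma~\ref{lem:gevrey}}\label{app:gevrey}

Cauchy's estimate on discs of radius $c(1-\tau^2)$ gives
\[
|\chi^{(i)}|\le C^{i+1}(i!)^{1+1/m}\le C^{i+1}(i!)^\beta.
\]
By \eqref{eq:scales}, $h^{-1}\le L^\beta$ and $N\le2L^\beta$. For $\phi\in\mathcal T_k$, Leibniz's rule therefore gives
\[
|\partial_t^n\partial_x^\alpha(\chi_{k,j}\phi)|\le C^{n+|\alpha|+1}\max_{0\le i\le n}(i!)^\beta L^{\beta i}L^{2\beta(n-i)}L^{\beta|\alpha|}.
\]
For $p>0$ and an integer $l\ge0$, the exponential series gives $L^{pl}\le(4p)^{pl}(l!)^pe^{L/4}$. Applying this to the three powers of $L$, we obtain
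\[
e^{-L}|\partial_t^n\partial_x^\alpha(\chi_{k,j}\phi)|\le C^{n+|\alpha|+1}(n!)^{2\beta}(|\alpha|!)^\beta e^{-L/4}\le C'(n!)^s(|\alpha|!)^{s/2}e^{-L/4}.
\]
The last inequality uses $2\beta<s$. At each time and each scale, at most two values of $j$ contribute to \eqref{eq:potential}. Since $\sum_kN^{d+2}e^{-L/4}<\infty$, the series and all its derivatives converge uniformly, and \eqref{eq:small} holds for large $k_0$.\ $\Box$

\begingroup
\small
\begin{thebibliography}{99}

\bibitem{BRT03} V. Barbu, A. R\u{a}\c{s}canu, and G. Tessitore, Carleman estimates and controllability of linear stochastic heat equations, \emph{Appl. Math. Optim.} 47 (2003), 97--120.

\bibitem{EFV06} L. Escauriaza, F. J. Fern\'andez, and S. Vessella, Doubling properties of caloric functions, \emph{Appl. Anal.} 85 (2006), 205--223.

\bibitem{FI96} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

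\bibitem{HPRY24} M. Hairer, S. Punshon-Smith, T. Rosati, and J. Yoo, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations, preprint, 2024.

\bibitem{HP26} V. Hern\'andez-Santamar\'ia and L. Peralta, Controllability of the stochastic heat equation with spatially dependent or nonlinear noise, arXiv:2612.04791.

\bibitem{HLT26} Y. Hu, G. Liu, and S. Tang, Vector- and operator-valued backward stochastic equations with finite-variation drivers and a maximum principle for singular stochastic control in infinite dimensions, arXiv:2610.01545.

\bibitem{HL26} F. Huang and Z. Liu, A counterexample to single-control null controllability of stochastic heat equations, arXiv:2611.34337.

\bibitem{Ka90} Y. Kannai, Nonexistence for a boundary value problem arising in parabolic theory, \emph{Israel J. Math.} 71 (1990), 349--351.

\bibitem{LR95} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995), 335--356.

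\bibitem{LT23} G. Liu and S. Tang, Maximum principle for optimal control of stochastic evolution equations with recursive utilities, \emph{SIAM J. Control Optim.} 61 (2023).

\bibitem{LiuWu26} Y. Liu and W. Wu, Null and approximate controllability of stochastic parabolic equations from measurable space--time sets, arXiv:2611.40695.

\bibitem{Lu11} Q. L\"u, Some results on the controllability of forward stochastic heat equations with control on the drift, \emph{J. Funct. Anal.} 260 (2011), 832--851.

\bibitem{LW26a} Q. L\"u and Y. Wang, Null controllability of a stochastic parabolic equation with a space-dependent analytic noise coefficient, arXiv:2609.28937.

\bibitem{LW26b} Q. L\"u and Y. Wang, Controllability of stochastic evolution equations via samplewise deterministic controllability of random-coefficient evolution equations, arXiv:2611.35354.

\bibitem{LZ22} Q. L\"u and X. Zhang, A concise introduction to control theory for stochastic partial differential equations, arXiv:2101.10678.

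\bibitem{MK09} T. Meurer and A. Kugi, Tracking control for boundary controlled parabolic PDEs with varying parameters: combining backstepping and differential flatness, \emph{Automatica} 45 (2009), 1182--1194.

\bibitem{PWZ14} K. D. Phung, L. Wang, and C. Zhang, Bang-bang property for time optimal control of semilinear heat equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 477--499.

\bibitem{Po96} C.-C. Poon, Unique continuation for parabolic equations, \emph{Comm. Partial Differential Equations} 21 (1996), 521--539.

\bibitem{TZ09} S. Tang and X. Zhang, Null controllability for forward and backward stochastic parabolic equations, \emph{SIAM J. Control Optim.} 48 (2009), 2191--2216.

\bibitem{VTC08} R. V\'azquez, E. Tr\'elat, and J.-M. Coron, Control for fast and stable laminar-to-high-Reynolds-numbers transfer in a 2D Navier--Stokes channel flow, \emph{Discrete Contin. Dyn. Syst. Ser. B} 10 (2008), 925--956.

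\end{thebibliography}
\endgroup

\end{document}
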